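\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\Ent}{\mathcal H}
\newcommand{\Sl}{|\partial\mathcal H|}
\newcommand{\B}{\mathcal B}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\up}{\underline p}
\newcommand{\dx}{\,\mathrm d}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\step}[2]{\smallskip\noindent{\it\underline{Step #1:} #2}}

\begin{document}

\title[Gradient flows for the $L^\infty$-optimal transport]{Kantorovich potentials and gradient flows for the $L^\infty$-optimal transport problem}
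\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Jordan--Kinderlehrer--Otto theorem for the distance $\W_\infty$. When a free energy $\int f(\rho)+V\rho$ is minimized on a $\W_\infty$-ball, the pressure of the minimizer is a Kantorovich potential for the dual problem of Barron, Bocea and Jensen. Using these potentials we show that, in every dimension, the iterated minimizers converge strongly to the unique entropy solution of a diffusion equation with speed at most one. This covers the Fokker--Planck energy with any continuous potential, and the porous medium energies with convex or Morse potentials, vacuum included. As an application of the same duality, we prove that under non-negative Ricci curvature the entropy has a unique curve of maximal slope for $\W_\infty$. The scheme approximates it with an error bound which depends neither on time nor on the dimension, and on compact spaces positive data reach equilibrium in finite time.
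\end{abstract}

\maketitle

\section{Introduction}

The distance $\W_\infty$ between two compactly supported probability measures on $\R^d$ is the least possible length of the longest displacement in a transport from one to the other:
$$ \W_\infty(\mu,\nu):=\min_{\gamma\in\Pi(\mu,\nu)}\|y-x\|_{L^\infty_\gamma}, $$
$\Pi(\mu,\nu)$ being the set of transport plans. Champion, De Pascale and Juutinen \cite{CDJ} singled out the local solutions of this problem, and a dual problem was later found by Barron, Bocea and Jensen \cite{BBJ}. Its solutions, the {\it Kantorovich potentials}, are the pairs $(\varphi,\psi)\in L^1_\mu\times L^1_\nu$ such that
\begin{equation}\label{dual}
\varphi(x)+\psi(y)\le0\ \text{ if }|y-x|\le\W_\infty(\mu,\nu),\qquad \int\varphi\dx\mu+\int\psi\dx\nu=0,
\end{equation}
the inequality being required for $\mu$-a.e.~$x$ and $\nu$-a.e.~$y$. The null pair always qualifies, so the issue is to find potentials which carry information. De Pascale and Louet \cite{DL} did this on the real line and deduced the structure of the optimal plans. Potentials of a related kind were recently built by De Pascale and Pegon \cite{DP} for the cost $-x\cdot y$.

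For the distances $\W_r$ with $r<\infty$, potentials do more than describe plans: they give the optimality conditions of variational problems in the space of measures. This underlies the discovery, by Jordan, Kinderlehrer and Otto \cite{JKO,Otto}, that the Fokker--Planck and porous medium equations are the steepest descents for $\W_2$ of the free energies
\begin{equation}\label{energy}
\F(\rho):=\int\big(f(\rho)+V\rho\big).
\end{equation}
For the other finite exponents we refer to \cite{Agueh,AGS,CS}. For $\W_\infty$, steepest descent with time step $\tau$ consists in iterating the map
\begin{equation}\label{scheme}
J_\tau\mu:=\operatorname{argmin}\big\{\F(\sigma)\,:\,\W_\infty(\mu,\sigma)\le\tau\big\},
\end{equation}
and the formal limit as $\tau\to0$ is
\begin{equation}\label{pde}
\partial_t\rho=\dive\Big(\rho\,\frac{\nabla p}{|\nabla p|}\Big),\qquad p=f'(\rho)+V.
\end{equation}

When $V=0$, \eqref{pde} is the {\it heat equation in transparent media}. It is a limit case of the relativistic heat equation of Brenier \cite{Bre}, and Andreu, Caselles, Maz\'on and Moll \cite{ACMM} proved that it is well posed by nonlinear semigroup methods. McCann and Puel \cite{MP} constructed the relativistic heat flow by transport steps, for data bounded away from zero. Their cost is strictly convex on a ball, whereas the cost behind \eqref{scheme} vanishes on the ball. In metric spaces, subsequences of schemes such as \eqref{scheme} converge to curves of maximal slope under suitable assumptions on the slope \cite{RMS,WRB}, and Weigand, Roith and Burger \cite{WRB} described these curves for $\W_\infty$ when there is no diffusion ($f=0$). To our knowledge, the convergence of \eqref{scheme} to \eqref{pde} and the uniqueness of the curve of maximal slope were not known for any diffusive energy, and neither was the well-posedness of \eqref{pde} with a drift. \medskip

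This paper develops that theory. Our starting point is that the pressure $p$ of $J_\tau\mu$ gives a Kantorovich potential between $\mu$ and $J_\tau\mu$ (Theorem~\ref{ThmStep}). The main result, Theorem~\ref{ThmMain}, states that for bounded and compactly supported data the whole family of discrete solutions converges in $L^1$, and that its limit is the unique entropy solution of \eqref{pde}. It holds for every continuous $V$ if $f'(0)=-\infty$, as for $f(s)=s\log s$. It holds for every superlinear $f$ with $f''>0$ if $V$ is convex or, in dimension $d\ge2$, a Morse function.

In Section~\ref{SectAppl} we turn to the entropy on spaces with non-negative Ricci curvature. We prove that it has exactly one curve of maximal slope for $\W_\infty$ from each such datum, and we estimate the error of the scheme (Theorem~\ref{ThmSlope}). In $\R^d$ the role of the Fisher information is taken by the total variation: for $f(s)=s\log s$ and $V$ convex the estimate reads
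\begin{equation}\label{rate}
\sup_{n\ge0}\|J_\tau^n\rho_0-\rho(n\tau)\|_{L^1}\le\sqrt{8\tau\,|D\rho_0+\rho_0\nabla V|(\R^d)}.
\end{equation}
Two cases remain outside our results: singular initial measures, and arbitrary continuous potentials when $f'(0)$ is finite. \medskip

Several of our tools have known ancestors. That one point minimizes a whole family of convex energies is, in a finite setting, a theorem of Fujishige \cite{Fuj}; see \cite{Chan} for divergences on measurable spaces. The $L^1$-contraction of a transport step was proved by Jacobs, Kim and Tong \cite{JKT} for costs which admit optimal maps. Section~\ref{SectFlow} uses the doubling of variables of Kruzhkov and Kuznetsov \cite{Kru,Kuz}, with a kernel of the type introduced in \cite{YW}. In Section~\ref{SectAppl} we make quantitative Gigli's idea \cite{Gigli} of averaging two gradient flows of the entropy.

\section{Notations and the potentials of one step}\label{SectStep}

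In this section $(X,\dd)$ is a proper geodesic metric space, and $\m$ is a Borel measure which is positive and finite on balls and doubling on bounded sets, so that the Lebesgue density theorem holds. The main example is $\R^d$ with the Lebesgue measure. We write $B(x,\tau)$ for the open ball and $A^\tau:=\bigcup_{x\in A}B(x,\tau)$. All the measures that we transport are positive, finite and compactly supported, and those which are absolutely continuous are identified with their densities. A {\it $\tau$-plan} is a plan concentrated on $\{\dd(x,y)\le\tau\}$, and $\B_\tau(\mu)$ is the set of second marginals of the $\tau$-plans with first marginal $\mu$. It is the closed $\W_\infty$-ball of radius $\tau$ around $\mu$.

We always assume that $V$ is continuous and that
$$ f\in C([0,\infty))\cap C^2((0,\infty)),\qquad f(0)=0,\qquad f''>0,\qquad f'(+\infty)=+\infty. $$
The value $f'(0):=f'(0^+)$ may be $-\infty$. The energy $\F$ is given by \eqref{energy} on densities and is $+\infty$ on the other measures. The {\it pressure} of a density $\rho$ is $p=f'(\rho)+V$. Let $g$ be the inverse of $f'$, extended by $0$ to $[-\infty,f'(0)]$. The {\it equilibria} are the continuous functions
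$$ \beta_k:=g(k-V),\qquad k\in\R. $$
Notice that $\rho=g(p-V)$ and that $\{\rho>\beta_k\}\subset\{p>k\}\subset\{\rho\ge\beta_k\}$.

\begin{lem}\label{LemErosion}
For $\tau>0$ and a Borel function $p:X\to[-\infty,\infty)$, the function
$$ \up(x):=\essinf_{B(x,\tau)}p $$
is upper semicontinuous, and there is an $\m$-negligible Borel set $\mathcal N$ such that
\begin{equation}\label{admissible}
\up(x)\le p(y)\qquad\text{whenever } y\notin\mathcal N \text{ and } \dd(x,y)\le\tau.
\end{equation}
\end{lem}

\begin{proof}
If $\up(x)<a$, then $\{p<a\}$ has positive measure in $B(x,r)$ for some $r<\tau$, so $\up<a$ near $x$. Let $\mathcal N$ be the set of points which, for some rational $a$, belong to $\{p<a\}$ without being density points of it. Let $\dd(x,y)\le\tau$. Moving from $y$ towards $x$ along a geodesic, we see that $B(x,\tau)\cap B(y,r)$ contains a ball of radius $r/2$ for all small $r$. Hence $B(x,\tau)$ has positive lower density at $y$. If $y\notin\mathcal N$ and $a>p(y)$ is rational, $B(x,\tau)\cap\{p<a\}$ therefore has positive measure, and $\up(x)\le a$.
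\end{proof}

\begin{thm}\label{ThmStep}
For every measure $\mu$ and $\tau>0$, the energy $\F$ has a unique minimizer $\sigma=J_\tau\mu$ on $\B_\tau(\mu)$. It is a bounded density and, denoting its pressure by $p$:
\begin{enumerate}[label={\normalfont(\roman*)}]
\item for every $\tau$-plan $\gamma\in\Pi(\mu,\sigma)$, we have $\up(x)=p(y)$ for $\gamma$-a.e.~$(x,y)$;
\item $\int(\sigma-\beta_k)_+\le\int(\omega-\beta_k)_+$ for every density $\omega\in\B_\tau(\mu)$ and every $k$;
\item $\int(J_\tau\mu-J_\tau\mu')_+\le(\mu-\mu')_+(X)$ for every measure $\mu'$, of any mass. In particular $J_\tau$ preserves the order.
\end{enumerate}
\end{thm}

\begin{proof}
The set $\B_\tau(\mu)$ is convex and weakly compact, and it contains the bounded density $\int\one_{B(x,\tau)}/\m(B(x,\tau))\dx\mu(x)$. Since $f$ is strictly convex and superlinear, the minimizer exists and is unique.

Assume that (i) fails. By \eqref{admissible}, $\up(x)<p(y)$ on a set of positive $\gamma$-measure. We can then find $a<b$ and $\delta>0$ such that, with $S_x:=B(x,\tau)\cap\{p<a\}$, the set $\Gamma:=\{(x,y):\m(S_x)\ge\delta,\ p(y)>b\}$ has positive $\gamma$-measure. Let $\sigma^-\le\sigma$ be the second marginal of $\gamma|_\Gamma$, and let $\sigma^+$ be the bounded density $\int_\Gamma\one_{S_x}/\m(S_x)\dx\gamma$. For $0<\eps\le1/2$, the density $\sigma+\eps(\sigma^+-\sigma^-)$ belongs to $\B_\tau(\mu)$. If $p_\eps$ is its pressure, minimality and convexity give
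$$ \int p_\eps\,\sigma^-\le\int p_\eps\,\sigma^+. $$
As $\eps\downarrow0$, on $\{\sigma^+>0\}$ the function $p_\eps$ is bounded above and decreases to $p<a$. On $\{\sigma^->0\}$ it increases to $p>b$, and it is bounded below because $p_\eps\ge f'(\beta_b/2)+V$. By monotone convergence $b\,\gamma(\Gamma)\le a\,\gamma(\Gamma)$, a contradiction.

For (ii), let $E:=\{p>k\}$ and $A:=\{\up>k\}$. By (i) we have $\sigma(E)=\mu(A)$, and by \eqref{admissible} we have $\mu(A)\le\omega(E)$. Thus $\int(\sigma-\beta_k)_+=\int_E(\sigma-\beta_k)\le\int(\omega-\beta_k)_+$. Taking $\omega$ bounded and $k$ large shows that $\sigma$ is bounded.

For (iii), let $p'$ be the pressure of $\sigma':=J_\tau\mu'$, let $\gamma'\in\Pi(\mu',\sigma')$ be a $\tau$-plan, and set $E:=\{p>p'\}=\{\sigma>\sigma'\}$ and $A:=\{\up>\up'\}$. For $\gamma$-a.e.~$(x,y)$ with $y\in E$ we have $\up(x)=p(y)>p'(y)\ge\up'(x)$, so $\sigma(E)\le\mu(A)$. For $\gamma'$-a.e.~$(x,y)$ with $x\in A$ we have $p'(y)=\up'(x)<\up(x)\le p(y)$, so $\mu'(A)\le\sigma'(E)$. Subtracting gives (iii).
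\end{proof}

\begin{rmk}
By \eqref{admissible} and (i), the pair $(\up,-p)$ satisfies \eqref{dual} for $\nu=J_\tau\mu$, and this potential determines $J_\tau\mu=g(p-V)$. When $V=0$ the equilibria are the constants, so by (ii) the density $J_\tau\mu$ minimizes all convex internal energies at once. In contrast with the case of $\W_2$, the entropy and the porous medium energies then generate exactly the same scheme.
\end{rmk}

From now on, $\rho_0$ is a bounded and compactly supported probability density, and
$$ \rho^\tau(t):=J_\tau^{\lceil t/\tau\rceil}\rho_0,\qquad t\ge0. $$

\begin{lem}\label{LemEqui}
There are $k_0\in\R$ and a non-decreasing function $\varpi$ with $\varpi(0^+)=0$ such that, for all $\tau,s,t$, we have $\rho^\tau(t)\le\beta_{k_0}$ and
$$ \W_\infty(\rho^\tau(s),\rho^\tau(t))\le|t-s|+\tau,\qquad \|\rho^\tau(s)-\rho^\tau(t)\|_1\le\varpi(|t-s|+\tau). $$
\end{lem}

\begin{proof}
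Choose $k_0$ with $\rho_0\le\beta_{k_0}$. This bound propagates by Theorem~\ref{ThmStep}(ii) with $\omega=\mu$. The bound on $\W_\infty$ is the triangle inequality. For the last one, by Theorem~\ref{ThmStep}(iii), it suffices to show that $\omega_i:=J_{\tau_i}^{n_i}\rho_0\to\rho_0$ in $L^1$ if $n_i\tau_i\to0$. Now $\omega_i\to\rho_0$ weakly and $\F(\omega_i)\le\F(\rho_0)$. The lower semicontinuity of $\F$ along $(\omega_i+\rho_0)/2$ then gives
$$ \int\Big(\frac{f(\omega_i)+f(\rho_0)}2-f\Big(\frac{\omega_i+\rho_0}2\Big)\Big)\to0. $$
Since $f$ is strictly convex and the $\omega_i$ are uniformly bounded with uniformly bounded supports, they converge in measure, hence in $L^1$.
\end{proof}

\section{Construction of the gradient flow}\label{SectFlow}

In this section $X=\R^d$ with the Lebesgue measure $|\cdot|$, and we assume one of the following conditions:
\begin{enumerate}[label=(V\arabic*)]
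\item $f'(0)=-\infty$;
\item $V$ is convex;
\item $V\in C^2$ and $1/|\nabla V|\in L^1_{\rm loc}$.
\end{enumerate}
The last one holds for all Morse functions if $d\ge2$. The symbols $\nabla$, $D$ and $\dive$ refer to the space variables.

\begin{defi}
Let $\rho\in C([0,\infty);L^1)$ be non-negative and, on bounded time intervals, bounded with bounded support. We call $\rho$ an {\it entropy solution} of \eqref{pde} if there is a vector field $j$ with $|j|\le\rho$ and $\partial_t\rho+\dive j=0$ such that, for a.e.~$k\in\R$, $D\one_{\{p>k\}}$ is a Radon measure in $(0,\infty)\times\{\beta_k>0\}$ and
\begin{equation}\label{entropy}
\partial_t(\rho-\beta_k)_++\dive(\one_{\{p>k\}}\,j)+\beta_k|D\one_{\{p>k\}}|\le0 .
\end{equation}
The last measure is extended by zero, and both relations hold in the sense of distributions in $(0,\infty)\times\R^d$.
\end{defi}

Where everything is smooth and $\rho>0$, integrating \eqref{entropy} in $k$ gives $j\cdot\nabla p+\rho|\nabla p|\le0$, so $j=-\rho\nabla p/|\nabla p|$ wherever $\nabla p\neq0$. For $V=0$, \eqref{entropy} is the level-by-level form of the usual entropy condition for transparent media, compare \cite[Section~3]{GMP}.

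\begin{thm}\label{ThmMain}
Equation \eqref{pde} has a unique entropy solution $\rho$ with $\rho(0)=\rho_0$, and for every $T>0$
$$ \lim_{\tau\to0}\ \sup_{0\le t\le T}\|\rho^\tau(t)-\rho(t)\|_1=0. $$
Moreover $\W_\infty(\rho(s),\rho(t))\le|t-s|$, and two such solutions satisfy $\int(\rho(t)-\rho'(t))_+\le\int(\rho_0-\rho_0')_+$.
\end{thm}

We first derive a discrete form of \eqref{entropy} from the potentials. This inequality does not control the level sets near vacuum, so we then modify the scheme by a small source which keeps it positive. Finally we compare all solutions, discrete or not, with the modified scheme.

\subsection{Properties of the level sets of the potentials}

Fix $T>0$ and $\tau\le1$. Let $\sigma_0$ and $e$ be compactly supported non-negative integrable functions, and let
\begin{equation}\label{source}
\sigma_n:=J_\tau(\sigma_{n-1}+e),\qquad 1\le n\le\lceil T/\tau\rceil.
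\end{equation}
Let $M$ be a bound for the masses of the $\sigma_n$. Denote by $p_n$ the pressure of $\sigma_n$ and by $\gamma_n$ a $\tau$-plan from $\sigma_{n-1}+e$ to $\sigma_n$. The {\it flux} $j_n$ is the second marginal of the vector measure $\tau^{-1}(y-x)\gamma_n$, so that $|j_n|\le\sigma_n$. For $t\in((n-1)\tau,n\tau]$ we set $(\sigma,p,j)(t):=(\sigma_n,p_n,j_n)$, and we define the {\it dissipation} at level $k$ as the measure $\lambda_k$ with density
$$ \lambda_k(t,\cdot):=\tau^{-1}\beta_k\,\one_{\{\up_n\le k<p_n\}}. $$

\begin{lem}\label{LemDiscrete}
Let $k\in\R$, $\xi\in C^1_c([0,T)\times\{\beta_k>0\};\R^d)$ and $0\le\psi\in C^2_c([0,T)\times\R^d)$. Then $\lambda_k$ has mass at most $M$ on $(0,T)\times\R^d$ and, with $C=C(d,M,T)$,
\begin{align}
\iint\one_{\{p>k\}}\dive\xi&\le\int\frac{|\xi|+\tau|\dive\xi|}{\beta_k}\dx\lambda_k,\label{per}\\
\int\psi\dx\lambda_k&\le\iint\Big((\beta_k-\sigma)_+\partial_t\psi-\one_{\{p\le k\}}\,j\cdot\nabla\psi\Big)\label{super}\\
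&\qquad+\int(\beta_k-\sigma_0)_+\psi(0)+C\tau\|\psi\|_{C^2}.\notag
\end{align}
If $e=0$, we also have
\begin{align}
\int\psi\dx\lambda_k&\le\iint\Big((\sigma-\beta_k)_+\partial_t\psi+\one_{\{p>k\}}\,j\cdot\nabla\psi\Big)\label{sub}\\
&\qquad+\int(\sigma_0-\beta_k)_+\psi(0)+C\tau\|\psi\|_{C^2}.\notag
\end{align}
\end{lem}

\begin{proof}
Fix $n$ and put $\mu:=\sigma_{n-1}+e$, $E:=\{p_n>k\}$, $A:=\{\up_n>k\}$. By \eqref{admissible}, $A^\tau\subset E$ up to a null set. Hence the Lipschitz function $u:=(1-\operatorname{dist}(\cdot,A)/\tau)_+$, which is zero if $A$ is empty, satisfies a.e.
$$ \one_A\le u\le\one_E,\qquad|\nabla u|\le\tau^{-1}\one_{E\setminus A}. $$
Writing $\int_E\dive\xi=-\int\xi\cdot\nabla u+\int(\one_E-u)\dive\xi$ gives \eqref{per}. (This is the classical way to bound a perimeter by a Minkowski content.)

By Theorem~\ref{ThmStep}(i), $x\in A$ if and only if $y\in E$, for $\gamma_n$-a.e.~$(x,y)$. So, for $0\le\phi\in C^2_c(\R^d)$,
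$$ \int_E\phi\,\sigma_n-\int_A\phi\,\mu=\int_{\{y\in E\}}(\phi(y)-\phi(x))\dx\gamma_n=\tau\int_Ej_n\cdot\nabla\phi+O(M\tau^2\|\phi\|_{C^2}), $$
and the same holds for the complements $E^c$ and $A^c$. Since $\int_E\phi\beta_k=\int_A\phi\beta_k+\int_{E\setminus A}\phi\beta_k$, we get, up to the same error,
\begin{align*}
\int_{E\setminus A}\phi\beta_k&\le\int\phi(\mu-\beta_k)_+-\int\phi(\sigma_n-\beta_k)_++\tau\int_Ej_n\cdot\nabla\phi,\\
\int_{E\setminus A}\phi\beta_k&\le\int\phi(\beta_k-\mu)_+-\int\phi(\beta_k-\sigma_n)_+-\tau\int_{E^c}j_n\cdot\nabla\phi.
\end{align*}
The first inequality holds for $\phi=1$ with no error. Summing it over $n$ bounds the mass of $\lambda_k$ by $\int\sigma_0+\lceil T/\tau\rceil\int e\le M$.

For \eqref{super} and \eqref{sub}, take $\phi=\psi((n-1)\tau,\cdot)$, use $(\beta_k-\mu)_+\le(\beta_k-\sigma_{n-1})_+$, and sum by parts in $n$. In the terms containing $\lambda_k$ and $j$, replacing $\psi((n-1)\tau,\cdot)$ by $\psi(t,\cdot)$ costs at most $C\tau\|\psi\|_{C^2}$.
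\end{proof}

An entropy solution with datum $\rho_0$ has mass one at all times. With $\lambda_k:=\beta_k|D\one_{\{p>k\}}|$ and $\tau=0$, it satisfies \eqref{per} and \eqref{sub} for a.e.~$k$ and for test functions vanishing near $t=0$. Testing \eqref{entropy} with cut-off functions increasing to $1$ shows that this $\lambda_k$ has mass at most $1$.

\subsection{Construction of a barrier against vacuum}

The next lemma is the only place where (V1)--(V3) are used.

\begin{lem}\label{LemBarrier}
Let $K$ be a closed ball and $h>0$. There is a bounded density $b$ supported in $K$, with $\inf_Kb>0$ and $\int b\le h$, which has the following property. For all small $\tau$ there is a compactly supported density $e$ with $\int e\le h\tau$ and $J_\tau(b+e)\ge b$.
\end{lem}

\begin{proof}
Fix $a>0$. Under (V1), let $b:=\beta_k\one_K$, with $k$ so negative that $b\le a$, and let $q:=k$. Otherwise, let $b:=a\one_K$ and $q:=f'(a)+V$. In all cases $q$ is the pressure of $b$ on $K$. Below, $C$ depends neither on $a$ nor on $\tau$.

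\step{I}{there are Borel sets $G,Q\subset K$, which cover $K$ up to a null set, and a Borel map $S:G\to K$ with the following properties. Each $y\in G$ is a minimum point of $q$ on $\overline B(S(y),\tau)$, this ball is contained in $K$, the measure $S_\#(b\one_G)$ is a density, and}
\begin{equation}\label{badset}
|Q^\tau|\le C\tau,\qquad\int\big(S_\#(b\one_G)-b\big)_+\le Ca\tau.
\end{equation}
Let $K'$ be the ball concentric with $K$ whose radius is smaller by $2\tau$. Under (V1) we take $G=K'$, $Q=K\setminus K'$ and $S={\rm id}$.

Under (V2), let $\Lambda:=0$, $Q:=K\setminus K'$, and let $G$ be the set of points of $K'$ where $V$ is twice differentiable in the sense of Alexandrov. Under (V3), let $\Lambda$ bound $\|D^2V\|$ on $K^1$, and let $G:=K'\cap\{|\nabla V|>\Lambda\tau\}$ and $Q:=K\setminus G$. In this last case $Q^\tau$ is covered by a shell of width $4\tau$ and by $K^1\cap\{|\nabla V|\le2\Lambda\tau\}$, whose measure is at most $2\Lambda\tau\int_{K^1}1/|\nabla V|$. So the first bound in \eqref{badset} holds in both cases.

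We set $S(y):=y+\tau\mathbf n(y)$, where $\mathbf n:=\nabla V/|\nabla V|$, and $\mathbf n:=0$ where $\nabla V=0$. If $\nabla V(y)=0$ with $y\in G$, we are in the convex case and $y$ is a global minimum point. Otherwise, every $z\in\overline B(S(y),\tau)$ satisfies $\mathbf n(y)\cdot(z-y)\ge|z-y|^2/(2\tau)$, so that
$$ V(z)-V(y)\ge\Big(\frac{|\nabla V(y)|}\tau-\Lambda\Big)\frac{|z-y|^2}2, $$
and $y$ is the only minimum point of $V$ on this ball. It follows that $S$ is injective.

The map $S$ is approximately differentiable a.e.~in $G$. Its Jacobian is $1$ a.e.~on $\{\nabla V=0\}$. Elsewhere, with $P:=I-\mathbf n\otimes\mathbf n$,
$$ \det\nabla S=\det\Big(I+\tau\frac{P\,D^2V}{|\nabla V|}\Big)=\det\Big(I+\tau\frac{P\,D^2V\,P}{|\nabla V|}\Big)\ge\Big(1-\frac{\tau\Lambda}{|\nabla V|}\Big)^d>0. $$
By the area formula for injective approximately differentiable maps \cite[Lemma~5.5.3]{AGS}, $S_\#(a\one_G)$ has density $(a/\det\nabla S)\circ S^{-1}$ on $S(G)$. The integral in \eqref{badset} thus equals $a\int_G(1-\det\nabla S)_+$. This is zero under (V2), and at most $ad\tau\Lambda\int_K1/|\nabla V|$ under (V3).

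\step{II}{if $\mu:=S_\#(b\one_G)+2^{d+2}a\one_{Q^\tau}$ and $\tau$ is small, then $\sigma:=J_\tau\mu\ge b$.} Let $p$ be the pressure of $\sigma$, let $\gamma\in\Pi(\mu,\sigma)$ be a $\tau$-plan, and let $E:=\{y\in K\setminus\mathcal N:p(y)<q(y)\}$, with $\mathcal N$ as in Lemma~\ref{LemErosion}. We have to show that $|E|=0$.

Suppose that $y\in E\cap Q$. Then $\up<q(y)$ on $B(y,\tau)$. By Theorem~\ref{ThmStep}(i), $\gamma$ sends the mass of this ball to points $z\in B(y,2\tau)$ with $p(z)<q(y)$. At such points $\sigma(z)\le g(f'(a)+V(y)-V(z))\le2a$, if $\tau$ is small. Hence $\mu(B(y,\tau))\le2^{d+1}a|B(y,\tau)|$, which contradicts the definition of $\mu$. Thus $E\subset G$ up to a null set.

Now let
$$ A:=\Big\{x\,:\,\overline B(x,\tau)\subset K,\ \ \up(x)<\min_{\overline B(x,\tau)}q\Big\}. $$
For $y\in E\cap G$ we have $\up(S(y))\le p(y)<q(y)$, so $S(y)\in A$. Therefore $\mu(A)\ge\int_Eb$. On the other hand, $\gamma$ sends $A$ into $E$ by Theorem~\ref{ThmStep}(i), so $\mu(A)\le\int_E\sigma$. Since $\sigma<b$ on $E$, we get $|E|=0$.

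To conclude, take $e:=(\mu-b)_+$. Then $J_\tau(b+e)\ge J_\tau\mu\ge b$, and $\int e\le Ca\tau$ by \eqref{badset}. It suffices to choose $a$ small enough.
\end{proof}

\subsection{Comparison and convergence}

The following proposition gives convergence and uniqueness at the same time.

\begin{prop}\label{PropCompare}
Let $T,\theta>0$, and let a finite (possibly empty) family of entropy solutions with datum $\rho_0$ be given. There is $\tilde\sigma\in L^1((0,T)\times\R^d)$ such that
$$ \int_0^T\|\rho(t)-\tilde\sigma(t)\|_1\dx t\le\theta $$
whenever $\rho$ belongs to this family, or $\rho=\rho^\tau$ with $\tau$ small enough.
\end{prop}

\begin{proof}
We work on the time interval $[0,T+1)$. Let $\rho$ be one of the given solutions (and then $\tau=0$) or $\rho^\tau$ with $\tau\le1$. Let $p$, $j$, $\lambda_k$ be its pressure, flux and dissipation. All these $\rho$ are bounded by one constant $R$ and supported in one ball $K_0$.

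\step{I}{the competitor.} Fix $h\in(0,1)$, and apply Lemma~\ref{LemBarrier} to the closure $K$ of $K_0^1$. Let $c:=\min(R,\inf_Kb)$. For a small time step $\tau'$, let $\sigma$ be given by \eqref{source} with $\sigma_0:=\max(\rho_0,b)$ and with the source $e$ of that lemma. By induction $\sigma_n\ge J_{\tau'}(b+e)\ge b$, so
\begin{equation}\label{sigma}
\sigma\ge c\ \text{ on }K,\qquad\int\sigma(s)\le1+(T+3)h.
\end{equation}
We denote by $q$, $i$, $\kappa_l$ the pressure, flux and dissipation of $\sigma$. From now on $\rho,p,j$ are evaluated at $(t,x)$, and $\sigma,q,i$ at $(s,y)$ with $y\in K$.

\step{II}{the test functions.} Let $\alpha\in C^2_c([0,T+1))$ be non-increasing, with $\alpha\le T+1$ and $\alpha'=-1$ on $[0,T]$. Let $\vartheta$ and $\eta$ be smooth probability densities with compact supports in $(0,h)$ and in $B(0,\eps)$, where $\eps<1$. We set
$$ \Phi(t,x,s,y):=\alpha(t)\,\vartheta(t-s)\,\eta(x-y). $$
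For $\delta>0$, let $\zeta$ be a continuous probability density with compact support in $(0,\delta)$ such that
\begin{equation}\label{kernel}
r\,\zeta(r)\le\delta\qquad\text{for all }r.
\end{equation}
It exists because $\int_0^\delta\mathrm dr/r=\infty$. Finally, let $v$ be the modulus of continuity of $V$ on $K^1$, evaluated at $\eps$. We will choose $h$, then $\delta$ and $\zeta$, then $\eps$. The constants $C$ may depend on $h$ but not on $\delta,\eps,\tau,\tau'$, and $o(1)$ tends to $0$ as $\tau,\tau'\to0$, the other parameters being fixed.

Define
$$ U:=\{(t,x):\rho\ge c/2\},\qquad U':=\{(s,y):y\in K,\ \sigma\le2R\}. $$
On these sets the densities lie in $[c/2,2R]$, and $g$ is Lipschitz and at least $c/4$ on a neighbourhood of $f'([c/2,2R])$. So, for small $\delta,\eps$ and $|x-y|\le\eps$:
\begin{equation}\label{mismatch}
\begin{aligned}
&\beta_k(x)\ge\tfrac c4,\ \ |\beta_k(x)-\sigma|\le C(k-q+v)&&\text{if }(s,y)\in U',\ 0<k-q<\delta,\\
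&\beta_l(y)\ge\tfrac c4,\ \ |\beta_l(y)-\rho|\le C(p-l+v)&&\text{if }(t,x)\in U,\ 0<p-l<\delta.
\end{aligned}
\end{equation}
All these levels $k,l$ lie in an interval of length at most $C$. Moreover, for small $\eps$ and $|x-y|\le\eps$, the inequality $p>q$ implies $(t,x)\in U$ and $(s,y)\in U'$, because $\rho\le R$ and $\sigma\ge c$. Hence the function
$$ Z:=\int_{-\infty}^{p-q}\zeta=\int\one_{\{p>k\}}\,\zeta(k-q)\dx k=\int\one_{\{q\le l\}}\,\zeta(p-l)\dx l $$
vanishes outside $U\times U'$ on the support of $\Phi$.

\step{III}{doubling of variables.} We apply \eqref{sub} to $\rho$ with $\psi=\Phi(\cdot,\cdot,s,y)$, which vanishes near $t=0$. We multiply by $\zeta(k-q)$ and integrate in $k$ and in $(s,y)\in U'$. Likewise, we apply \eqref{super} to $\sigma$ at level $l$ with $\psi=\Phi(t,x,\cdot,\cdot)$, multiply by $\zeta(p-l)$ and integrate in $l$ and in $(t,x)\in U$. We obtain
\begin{equation}\label{doubling}
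\begin{aligned}
\mathcal D&\le\int H\,\partial_t\Phi+\int Z\,j\cdot\nabla_x\Phi+o(1),\\
\mathcal D'&\le\int H'\,\partial_s\Phi-\int Z\,i\cdot\nabla_y\Phi+\int_{\{s=0\}}H'\Phi+o(1),
\end{aligned}
\end{equation}
where
$$ H:=\one_{U'}\!\int(\rho-\beta_k(x))_+\zeta(k-q)\dx k,\qquad H':=\one_U\!\int(\beta_l(y)-\sigma)_+\zeta(p-l)\dx l, $$
and $\mathcal D,\mathcal D'$ are the finite quantities
\begin{align*}
\mathcal D&:=\int_{U'}\int\zeta(k-q)\Big(\int\Phi\dx\lambda_k(t,x)\Big)\mathrm dk\dx s\dx y,\\
\mathcal D'&:=\int_U\int\zeta(p-l)\Big(\int\Phi\dx\kappa_l(s,y)\Big)\mathrm dl\dx t\dx x.
\end{align*}

\step{IV}{the flux of each solution is absorbed by the dissipation of the other.} Since $\nabla_x\Phi=-\nabla_y\Phi$, and since a divergence has zero integral,
$$ \int Z\,j\cdot\nabla_x\Phi=\int_U\int\zeta(p-l)\Big(\iint\one_{\{q>l\}}\dive_y(\Phi j)\dx s\dx y\Big)\mathrm dl\dx t\dx x. $$
By \eqref{mismatch}, we may apply \eqref{per} to $\sigma$ with $\xi=\Phi(t,x,\cdot,\cdot)\,j(t,x)$. As $|j|\le\rho$, the inner integral is at most $\int\Phi\,\rho/\beta_l(y)\dx\kappa_l+o(1)$. By \eqref{mismatch} and \eqref{kernel},
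$$ \zeta(p-l)\,\frac\rho{\beta_l(y)}\le\zeta(p-l)+C\big(\delta+\|\zeta\|_\infty v\big). $$
Now $\iint\Phi\dx t\dx x\le T+1$, the masses of the $\kappa_l$ are bounded by $T+4$, and $l$ ranges in a bounded interval. Therefore
$$ \int Z\,j\cdot\nabla_x\Phi\le\mathcal D'+C\big(\delta+\|\zeta\|_\infty v\big)+o(1). $$
Symmetrically, applying \eqref{per} to $\rho$ with $\xi=\Phi(\cdot,\cdot,s,y)\,i(s,y)$,
\begin{align*}
-\int Z\,i\cdot\nabla_y\Phi&=\int_{U'}\int\zeta(k-q)\Big(\iint\one_{\{p>k\}}\dive_x(\Phi i)\dx t\dx x\Big)\mathrm dk\dx s\dx y\\
&\le\mathcal D+C\big(\delta+\|\zeta\|_\infty v\big)+o(1).
\end{align*}

\step{V}{conclusion.} We add the two inequalities in \eqref{doubling}. By Step~IV, $\mathcal D+\mathcal D'$ cancels. By \eqref{mismatch}, $H$ and $H'$ differ from $(\rho-\sigma)_+$ by at most $C(\delta+v)$; notice that $(\rho-\sigma)_+=0$ outside $U\times U'$. Since $(\partial_t+\partial_s)\Phi=\alpha'\vartheta\eta$ and $\sigma_0\ge\rho_0$, we find
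$$ \int_{\{t<T\}}(\rho-\sigma)_+\,\vartheta(t-s)\,\eta(x-y)\le\mathcal E, $$
where
\begin{align*}
\mathcal E:={}&(T+1)\Big(\sup_{t\le h}\|\rho(t)-\rho_0\|_1+\sup_{|z|\le\eps}\|\rho_0-\rho_0(\cdot-z)\|_1\Big)\\
&+C\big(\delta+(1+\|\zeta\|_\infty)v\big)+o(1).
\end{align*}
Let $\tilde\sigma(t,x):=\int_0^t\int_{\R^d}\vartheta(t-s)\eta(x-y)\sigma(s,y)\dx y\dx s$. If $x\in K_0$, only points $y\in K$ contribute, so Jensen's inequality gives $\int_h^T\int(\rho-\tilde\sigma)_+\le\mathcal E$. Using the identity $|\rho-\tilde\sigma|=2(\rho-\tilde\sigma)_++\tilde\sigma-\rho$ and \eqref{sigma}, we get
$$ \int_0^T\|\rho-\tilde\sigma\|_1\dx t\le2\mathcal E+2h+T(T+3)h. $$
By Lemma~\ref{LemEqui}, or by continuity in the case of an entropy solution, $\sup_{t\le h}\|\rho(t)-\rho_0\|_1$ is small when $h$ and $\tau$ are small. Choosing $h$, $\delta$, $\eps$, $\tau'$ in this order makes the right-hand side at most $\theta$ for all small $\tau\ge0$.
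\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
By Proposition~\ref{PropCompare}, there is at most one entropy solution, and $(\rho^\tau)$ is Cauchy in $L^1((0,T)\times\R^d)$ as $\tau\to0$, for each $T$. By Lemma~\ref{LemEqui} the convergence is locally uniform in time, and the limit $\rho$ is continuous in $L^1$ with $\rho(0)=\rho_0$. The bounds of that lemma and Theorem~\ref{ThmStep}(iii) pass to the limit. It remains to prove that $\rho$ is an entropy solution.

Along a sequence $\tau\to0$, we have $\rho^\tau\to\rho$ a.e., and the fluxes $j^\tau$ converge weakly-$*$, locally in time, to some $j$ with $|j|\le\rho$. The Taylor expansion in the proof of Lemma~\ref{LemDiscrete}, applied with $A=E=\R^d$, gives $\partial_t\rho+\dive j=0$. For all but countably many $k$, the set $\{p=k\}$ is negligible, so $\one_{\{p^\tau>k\}}\to\one_{\{p>k\}}$ a.e. For such a $k$, let $\lambda$ be a weak limit of the measures $\lambda_k^\tau$ along a subsequence. In the limit, \eqref{per} gives $\beta_k|D\one_{\{p>k\}}|\le\lambda$ on $(0,\infty)\times\{\beta_k>0\}$, and \eqref{sub} then gives \eqref{entropy}.
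\end{proof}

\section{Application: the curve of maximal slope of the entropy}\label{SectAppl}

We return to the spaces $(X,\dd,\m)$ of Section~\ref{SectStep}. The energy is now $\Ent(\rho):=\int\rho\log\rho\dx\m$, any potential being absorbed in $\m$. Its {\it slope} is
$$ \Sl(\mu):=\limsup_{\W_\infty(\mu,\omega)\to0}\frac{(\Ent(\mu)-\Ent(\omega))_+}{\W_\infty(\mu,\omega)}, $$
and is $+\infty$ if $\Ent(\mu)=+\infty$. A {\it curve of maximal slope} starting from $\rho_0$ is a curve $\omega$ of probability measures with $\omega(0)=\rho_0$ such that, for all $s,t\ge0$,
$$ \W_\infty(\omega(s),\omega(t))\le|t-s|,\qquad\Ent(\omega(t))+\int_0^t\Sl(\omega(r))\dx r\le\Ent(\rho_0). $$
This is the integrated form of the notion used in \cite{WRB}. Our curvature assumption is the following.

\begin{enumerate}[label=(C)]
\item For all probability measures $\mu_0,\mu_1$ with finite entropy and all $s\in(0,1)$, there is $\mu_s$ with $\W_\infty(\mu_0,\mu_s)\le s\W_\infty(\mu_0,\mu_1)$, $\W_\infty(\mu_s,\mu_1)\le(1-s)\W_\infty(\mu_0,\mu_1)$ and $\Ent(\mu_s)\le(1-s)\Ent(\mu_0)+s\Ent(\mu_1)$.
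\end{enumerate}

If this property holds with $\W_r$ in place of $\W_\infty$ for arbitrarily large $r$, then (C) follows by compactness and lower semicontinuity. It does hold for all $r\in(1,\infty)$ for log-concave measures on closed convex subsets of $\R^d$ \cite[Chapter~9]{AGS}, for weighted Riemannian and reversible Finsler manifolds with non-negative weighted Ricci curvature \cite{Kell}, and for compact non-branching $\mathsf{CD}(0,N)$ spaces \cite{ACCMS}.

\begin{lem}\label{LemSlope}
Assume {\rm(C)}, and let $\mu,\mu'$ be probability measures with finite entropy. Then
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\Sl(\mu)=\sup_{\tau>0}\tau^{-1}\big(\Ent(\mu)-\Ent(J_\tau\mu)\big)$;
\item $\tau\Sl(J_\tau\mu)\le\Ent(\mu)-\Ent(J_\tau\mu)\le\tau\Sl(\mu)$;
\item $2\Sl((\mu+\mu')/2)\le\Sl(\mu)+\Sl(\mu')$.
\end{enumerate}
Moreover $\Sl$ is lower semicontinuous along sequences which converge in $L^1$, are uniformly bounded and have uniformly bounded supports.
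\end{lem}

\begin{proof}
In (i), the inequality $\le$ follows from the definition of $J_\tau$. For the other one, apply (C) to $\mu$ and $J_\tau\mu$ and let $s\to0$. This also gives the second inequality in (ii).

Let $\omega$ have finite entropy and lie at distance $\eps>0$ from $\sigma:=J_\tau\mu$. Condition (C), applied to $\mu$ and $\omega$ with $s=\tau/(\tau+\eps)$, gives an element of $\B_\tau(\mu)$. Hence $\Ent(\sigma)\le(1-s)\Ent(\mu)+s\Ent(\omega)$, that is, $\tau(\Ent(\sigma)-\Ent(\omega))\le\eps(\Ent(\mu)-\Ent(\sigma))$. This proves (ii).

For (iii) we argue as in \cite{Gigli}. Put $\bar\mu:=(\mu+\mu')/2$ and
$$ \Delta(\mu,\mu'):=\tfrac12\Ent(\mu)+\tfrac12\Ent(\mu')-\Ent(\bar\mu). $$
This is the mean of the relative entropies of $\mu$ and $\mu'$ with respect to $\bar\mu$. Disintegrate a $\tau$-plan from $\bar\mu$ to $J_\tau\bar\mu$ into a Markov kernel $P$. By Jensen's inequality $\Delta(\mu P,\mu'P)\le\Delta(\mu,\mu')$, which means
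$$ 2\big(\Ent(\bar\mu)-\Ent(J_\tau\bar\mu)\big)\le\Ent(\mu)-\Ent(\mu P)+\Ent(\mu')-\Ent(\mu'P). $$
Since $\mu P\in\B_\tau(\mu)$ and $\mu'P\in\B_\tau(\mu')$, (iii) follows from (i). The last statement also follows from (i), because $\Ent$ and $\Ent\circ J_\tau$ are continuous along such sequences, by Theorem~\ref{ThmStep}(ii) and (iii).
\end{proof}

\begin{thm}\label{ThmSlope}
Assume {\rm(C)}. There is exactly one curve of maximal slope $\rho$ starting from $\rho_0$. As $\tau\to0$, $\rho^\tau(t)\to\rho(t)$ in $L^1$ uniformly for $t\ge0$, and
\begin{equation}\label{error}
\sup_{n\ge0}\|J_\tau^n\rho_0-\rho(n\tau)\|_1\le\sqrt{8\tau\,\Sl(\rho_0)}.
\end{equation}
\end{thm}

\begin{proof}
Call {\it $\tau$-descent} a sequence $(a_n)$ such that $a_0=\rho_0$ and
$$ \W_\infty(a_n,a_{n+1})\le\tau,\qquad\Ent(a_n)-\Ent(a_{n+1})\ge\tau\Sl(a_{n+1}). $$
By Lemma~\ref{LemSlope}(ii) the slope does not increase along the scheme, and $a_n=J_{\tau/N}^{nN}\rho_0$ is a $\tau$-descent for every integer $N\ge1$.

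\step{I}{two $\tau$-descents satisfy $\|a_n-b_n\|_1^2\le8\tau\Sl(\rho_0)$.} We may assume that $\Sl(\rho_0)<\infty$. The averages $c_n:=(a_n+b_n)/2$ satisfy $\W_\infty(c_n,c_{n+1})\le\tau$. By Lemma~\ref{LemSlope}(i) and (iii), $\Ent(c_n)-\Ent(c_{n+1})\le\frac\tau2(\Sl(a_n)+\Sl(b_n))$. Therefore the quantity
$$ \Delta(a_n,b_n)+\tfrac\tau2\big(\Sl(a_n)+\Sl(b_n)\big) $$
does not increase with $n$, and $\Delta(a_n,b_n)\le\tau\Sl(\rho_0)$. By Pinsker's inequality, $\Delta(a_n,b_n)\ge\frac12\|a_n-c_n\|_1^2=\frac18\|a_n-b_n\|_1^2$.

\step{II}{convergence.} Suppose that $\rho^\tau(t)\to\rho(t)$ in $L^1$ for all $t$, along some sequence $\tau\to0$. Then $\rho$ is $1$-Lipschitz for $\W_\infty$. For $s+\tau<t$, Lemma~\ref{LemSlope}(ii) gives
$$ \Ent(\rho^\tau(s))-\Ent(\rho^\tau(t))\ge\int_{s+\tau}^t\Sl(\rho^\tau(r))\dx r\ge(t-s-\tau)\Sl(\rho^\tau(t)). $$
By lower semicontinuity and Fatou's lemma, $\rho$ is a curve of maximal slope, and $(\rho(n\tau))_n$ is a $\tau$-descent for every $\tau>0$.

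If $\Sl(\rho_0)<\infty$, Step~I and Lemma~\ref{LemEqui} show that such a limit exists along $\tau=2^{-N}$. A second use of Step~I gives \eqref{error} for every $\tau$, and hence the uniform convergence of the whole family. A general $\rho_0$ is the $L^1$ limit of the data $J_\eps\rho_0$, which have finite slope by Lemma~\ref{LemSlope}(ii). By Theorem~\ref{ThmStep}(iii), the family $(\rho^\tau)$ is then again uniformly Cauchy.

\step{III}{uniqueness.} Let $\omega$ be another curve of maximal slope and $c:=(\rho+\omega)/2$. This curve is $1$-Lipschitz, and $\Ent(c(t))$ is locally bounded and lower semicontinuous in $t$. As in Step~I,
$$ \Ent(c(t))-\Ent(c(t+h))\le\tfrac h2\big(\Sl(\rho(t))+\Sl(\omega(t))\big). $$
Integrating on $(0,T)$ and dividing by $h$, we get
$$ \frac1h\int_0^h\Ent(c)-\frac1h\int_T^{T+h}\Ent(c)\le\Ent(\rho_0)-\tfrac12\Ent(\rho(T))-\tfrac12\Ent(\omega(T)). $$
As $h\to0$, this gives $\Delta(\rho(T),\omega(T))\le0$ at every Lebesgue point $T$ of $\Ent(c)$. So the two curves coincide a.e., and everywhere by continuity.
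\end{proof}

We now identify the slope in the Euclidean case. There the curve of Theorem~\ref{ThmSlope} and the solution of Theorem~\ref{ThmMain} are limits of the same scheme, so the next statement turns \eqref{error} into \eqref{rate}.

\begin{prop}
Let $X=\R^d$ and $\m=e^{-V}\mathrm dx$, with $V:\R^d\to\R$ convex. If $\mu=u\dx x$ has finite entropy, then $\Sl(\mu)=|Du+u\nabla V|(\R^d)\in[0,\infty]$.
\end{prop}

\begin{proof}
Call the right-hand side $\mathcal I(\mu)$. For $\xi\in C^1_c$ with $|\xi|\le1$, the measure $({\rm id}+\eps\xi)_\#\mu$ lies in $\B_\eps(\mu)$, and its entropy is $\Ent(\mu)-\eps\int(\dive\xi-\xi\cdot\nabla V)\dx\mu+o(\eps)$. Taking the supremum in $\xi$ gives $\Sl(\mu)\ge\mathcal I(\mu)$.

For the converse we prove that, when $\omega$ has finite entropy,
$$ \Ent(\mu)-\Ent(\omega)\le\W_\infty(\mu,\omega)\,\mathcal I(\mu), $$
an endpoint form of the HWI inequality of \cite{OV}. Convolution of both measures with a mollifier $\eta$ does not increase $\W_\infty$, and it increases $\mathcal I(\mu)$ by at most $\|(u*\eta)\nabla V-(u\nabla V)*\eta\|_1$. As $\eta$ concentrates, this error vanishes and the entropies converge. We may therefore assume that $\rho:=ue^V$ is Lipschitz.

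Let $K$ be a ball containing both supports, and set $\tilde\mu:=\mu+\eps\m|_K$ and $\tilde\omega:=\omega+\eps\m|_K$. Let $\gamma$ be optimal for $\W_r(\tilde\mu,\tilde\omega)$, and let $\mu_s:=((1-s)x+sy)_\#\gamma$. The entropy is convex along this curve \cite[Propositions~9.3.2 and~9.3.9]{AGS}, and it is also convex in the linear sense. Hence
$$ \Ent(\tilde\mu)-\Ent(\tilde\omega)\le\frac{\Ent(\tilde\mu)-\Ent(\mu_s)}s\le\frac1s\int\log(\rho+\eps)\dx(\tilde\mu-\mu_s). $$
As $s\to0$, the right-hand side tends to $\int\nabla\log(\rho+\eps)(x)\cdot(x-y)\dx\gamma$. This is at most $\|\nabla\log(\rho+\eps)\|_{L^{r/(r-1)}(\tilde\mu)}\W_r(\tilde\mu,\tilde\omega)$. Letting $r\to\infty$ gives the bound $\W_\infty(\mu,\omega)\int|\nabla\rho|\dx\m=\W_\infty(\mu,\omega)\mathcal I(\mu)$, and we conclude by letting $\eps\to0$.
\end{proof}

We end with a property that the linear heat flow does not have. The hypothesis below is the integrated form of Cheeger's isoperimetric inequality, and $\sup$, $\inf$ denote essential bounds.

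\begin{prop}
Let $X$ be compact with $\m(X)=1$, and let $\mathsf h>0$ be such that $\m(A^r)\ge e^{\mathsf hr}\m(A)$ for all Borel sets $A$ and all $r>0$ with $\m(A^r)\le1/2$. If $\inf\rho_0>0$, then for every $\tau$
$$ \rho^\tau(t)\equiv1\qquad\text{for all }\ t\ge\frac1{\mathsf h}\log\frac{\sup\rho_0}{\inf\rho_0}. $$
Under {\rm(C)}, the same is true for the curve of maximal slope.
\end{prop}

\begin{proof}
The constant density is fixed by $J_\tau$. So it suffices to show that, if $\mu$ is bounded away from $0$ and $\infty$ and $\sigma=J_\tau\mu$ is not constant, then $\sup\sigma/\inf\sigma\le e^{-\mathsf h\tau}\sup\mu/\inf\mu$.

Take $\inf\sigma<l<k<\sup\sigma$, and set $A:=\{\underline\sigma>k\}$ and $F:=\{\sigma\le l\}\setminus\mathcal N$. The pressure is an increasing function of $\sigma$, so \eqref{admissible} and Theorem~\ref{ThmStep}(i) give
\begin{gather*}
k\,\m(A^\tau)\le\sigma(\{\sigma>k\})=\mu(A)\le\m(A)\sup\mu,\\
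\m(F^\tau)\inf\mu\le\mu(\{\underline\sigma\le l\})=\sigma(F)\le l\,\m(F).
\end{gather*}
Both $A$ and $F$ have positive measure, and $\operatorname{dist}(A,F)\ge\tau$. Let $r\in[0,\tau]$ be the supremum of the $r'\in(0,\tau]$ with $\m(A^{r'})\le1/2$, or $0$ if there is none. Then $\m(A^\tau)\ge e^{\mathsf hr}\m(A)$. For $r<r'<\tau$, the set $F^{\tau-r'}$ is disjoint from $A^{r'}$, so its measure is less than $1/2$. Hence $\m(F^\tau)\ge e^{\mathsf h(\tau-r)}\m(F)$. Multiplying the four inequalities gives $k/l\le e^{-\mathsf h\tau}\sup\mu/\inf\mu$, as required.
\end{proof}

\end{document}
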